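\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\vr}{\varphi}
\newcommand{\czl}{\mu^-}
\newcommand{\czu}{\mu^+}
\newcommand{\bmu}{\bar\mu}
\newcommand{\Bott}{\mathfrak B}
\newcommand{\eq}{\mathrm{eq}}

\begin{document}

\title[Multiplicity of periodic orbits for degenerate contact forms]{Multiplicity of periodic orbits for degenerate contact forms with a lower bound on the index}
\author{Claude}
\date{Autonomous unpublished manuscript}

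\begin{abstract}
Let $M^{2n+1}$ be a simply connected contact manifold that bounds a Liouville domain with vanishing first Chern class and vanishing symplectic homology, for instance the standard sphere. We prove that a possibly degenerate Reeb flow on $M$ whose closed orbits have index at least $k$ has at least $k-1-\ell$ simple closed orbits. Here $\ell\le n/4$, and $\ell=0$ if $k\ge n-1$ or if a non-resonance condition holds. For $k\le n+1$, the bound previously known was about $k-n/2$. The result applies to dynamically convex forms on prequantizations with such a filling, including some whose base has minimal Chern number less than $n$. The main tool is the equality case of the Smith inequality in Floer homology.
\end{abstract}

\maketitle

\section{Introduction}

A Reeb flow on a prequantization $M^{2n+1}$ of a closed symplectic manifold $B$ is expected to have at least $r_B=\dim H_*(B;\Q)$ simple closed orbits. For the standard sphere $S^{2n+1}$ this is the conjectured bound $n+1$. Since the work of Long and Zhu \cite{LZ} on convex hypersurfaces, most progress in high dimensions has been made under hypotheses on the Conley--Zehnder indices.

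Abreu and Macarini \cite{AM1} considered monotone bases with minimal Chern number $c_B\ge n$. Under some conditions on the homology of $B$, they proved that a dynamically convex form has at least two contractible closed orbits, and at least $r_B$ if it is non-degenerate. They obtained similar conclusions assuming only that the indices are at least $n$.

The non-degenerate half of their theorem is now known under much weaker hypotheses; see \cite{GGM,AM2,Liu,Xie}. The degenerate half is harder. Suppose that all closed orbits have lower index at least $k$. Ginzburg and G\"urel \cite{GG} found about $k-n/2$ simple orbits on the sphere, and \cite{GGM} extends this to prequantizations; see also \cite{DL}. \c Cineli, Ginzburg and G\"urel \cite{CGG1} removed the deficit $n/2$ for dynamically convex forms on the sphere, that is, for $k=n+2$, and obtained $n+1$ orbits. Their proof rests on showing that the filtered symplectic homology is one-dimensional, and it uses dynamical convexity to do so. As far as we know, the deficit $n/2$ has remained for every $k\le n+1$.

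Our main result, Theorem \ref{main}, removes this deficit for $k\ge n-1$ and reduces it to at most $n/4$ for all $k$. Under a non-resonance condition it gives the bound $k-1$, which does not involve the dimension. The condition $c_B\ge n$ is replaced by the existence of a filling with vanishing symplectic homology.

The idea of combining the Smith inequality, a bound on the length of bars and index recurrence is due to \cite{CGG1}. The difference here is that we do not compute the dimension of the filtered homology. We work where this dimension is maximal, so that the Smith inequality is an equality. This forces each local homology class to have a successor and a predecessor, two degrees higher and lower, whatever the indices are. We then follow these classes through a common index jump.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{sec:results} contains the statements, and Section \ref{sec:back} the background on indices and symplectic homology. The equality case of the Smith inequality is studied in Section \ref{sec:smith}. The main theorem is proved in Section \ref{sec:proof}, and the remaining theorems in Section \ref{sec:rest}.

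\section{Statement of the results}\label{sec:results}

\subsection{Main result}

Throughout, $(M^{2n+1},\xi)$ is a closed contact manifold satisfying the following condition.
\begin{itemize}
\item[(V)] $M$ is simply connected and bounds a Liouville domain $W$ with $c_1(TW)=0$ and $SH_*(W;\Q)=0$.
\end{itemize}
We write $HC_*(\xi)$ for the positive $S^1$-equivariant symplectic homology of $W$ over $\Q$, graded by the Conley--Zehnder index. The lowest degree in which it is non-zero is denoted by $k_-$. A closed orbit $\ga$ has a nullity $\nu(\ga)$ and lower and upper indices $\czl(\ga)$ and $\czu(\ga)=\czl(\ga)+\nu(\ga)$. Following \cite{AM1}, a contact form is \emph{dynamically convex} if $\czl(\ga)\ge k_-$ for all $\ga$.

\begin{definition}
A simple closed orbit $\ga$ is \emph{non-resonant} if $\nu(\ga^j)$ and the parity of $\czl(\ga^j)$ do not depend on $j\ge1$.
\end{definition}

A non-resonant orbit may be degenerate, even totally degenerate.

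\begin{theorem}\label{main}
Let $(M^{2n+1},\xi)$ satisfy {\rm(V)} and let $k\ge1$ be an integer. Let $\alpha$ be a contact form supporting $\xi$ such that $\czl(\ga)\ge k$ for every closed orbit $\ga$.
\begin{itemize}
\item[(A)] The Reeb flow of $\alpha$ has at least $k-1-\ell$ simple closed orbits, where
\[
\ell=\begin{cases}0&\text{if }k\ge n-1,\\[2pt]
\min\left\{\left\lfloor\frac{n-k}{2}\right\rfloor,\left\lfloor\frac n4\right\rfloor\right\}&\text{if }k<n-1.\end{cases}
\]
\item[(B)] It has at least $k-1$ simple closed orbits in each of the following cases:
\begin{itemize}
\item[(i)] some closed orbit of least period is non-degenerate;
\item[(ii)] some simple orbit is non-degenerate and non-resonant;
\item[(iii)] every simple orbit that has a degenerate iterate is non-resonant.
\end{itemize}
\item[(C)] If $k=k_-\ge3$, it has at least two simple closed orbits.
\end{itemize}
\end{theorem}

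\begin{remark}\label{visible}
The proof uses the inequality $\czl(\ga)\ge k$ only for orbits with non-zero local homology.
\end{remark}

Suppose that $M$ is a prequantization of $B$. Then the Morse--Bott spectral sequence of the circle action gives $k_-=2c_B-n$; cf.\ \cite{AM1,GGM}. We obtain the following.

\begin{corollary}\label{preq}
Let $M$ be a prequantization of $B$ satisfying {\rm(V)}, with $c_B\le n$. Every dynamically convex contact form on $M$ has at least
\[
\max\{3c_B-2n-1,\ 2c_B-n-1-\lfloor n/4\rfloor\}
\]
simple closed orbits. It has at least two if $2c_B\ge n+3$, and at least $2c_B-n-1$ in the cases listed in Assertion {\rm(B)}.
\end{corollary}

\begin{remark}
Condition (V) holds for simply connected boundaries of subcritical Stein domains with $c_1=0$ \cite{Cie}. By \cite[Theorem 6.A]{BJ}, the complement of a smooth hyperplane section of a projective manifold with small dual is subcritical. Hence the corollary applies when $B$ is a smooth hyperplane section of the Grassmannian $Gr(2,2m+1)$, $m\ge2$, or of the spinor tenfold. In these examples $k_-$ equals $3$ and $5$ respectively, and $c_B<n$.
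\end{remark}

\subsection{The standard sphere}

Here $k_-=n+2$, and the case $k=n+2$ of Theorem \ref{main} is the multiplicity theorem of \cite{CGG1}. The next three cases read as follows.

\begin{corollary}
A contact form on the standard $S^{2n+1}$ whose closed orbits satisfy $\czl\ge n+1$, $\czl\ge n$ or $\czl\ge n-1$ has at least $n$, $n-1$ or $n-2$ simple closed orbits, respectively.
\end{corollary}

The middle hypothesis is the weak convexity condition of \cite{AM1}. Under it, the sharp bound needs far less than non-degeneracy of the form. Recall that an orbit is \emph{totally degenerate} if $1$ is the only eigenvalue of its linearized Poincar\'e map.

\begin{theorem}\label{sharp}
Let $\alpha$ be a contact form on the standard $S^{2n+1}$ with at least one non-degenerate simple closed orbit. Suppose that either
\begin{itemize}
\item all closed orbits satisfy $\czl\ge n+1$, or
\item all closed orbits satisfy $\czl\ge n$ and none of them is totally degenerate.
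\end{itemize}
Then $\alpha$ has at least $n+1$ simple closed orbits.
\end{theorem}

\subsection{The hypothesis on the index}

It is enough to exclude a single value of the index. Hypotheses of this kind appear, for non-degenerate forms, in \cite{AM2}.

\begin{theorem}\label{gap}
For $1\le k\le k_-$, Theorem \ref{main} remains true if the hypothesis $\czl\ge k$ is replaced by the hypothesis that no closed orbit $\ga$ satisfies $\czl(\ga)\le k-1\le\czu(\ga)$.
\end{theorem}

\begin{remark}
These results fall short of the conjectured bound $r_B$, and we do not expect the bound $k-1$ to be sharp for $k\le n+1$. We have not been able to take $\ell=0$ in general. Nor can we drop the vanishing of $SH_*(W)$. In particular, the unit cotangent bundles of spheres, which are treated in \cite{AM1}, are not covered.
\end{remark}

\section{Basic background on index theory and symplectic homology}\label{sec:back}

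From now on we assume that $\alpha$ has finitely many simple closed orbits, since otherwise there is nothing to prove. We fix an even integer $m>0$ divisible by the order of every root of unity that occurs as an eigenvalue of the linearized Poincar\'e map of a simple orbit.

\subsection{Indices}

The facts below are taken from \cite{Lon}. The mean index $\Delta(\ga)$ satisfies
\begin{equation}\label{mean}
\Delta(\ga)-n\le\czl(\ga)\le\czu(\ga)\le\Delta(\ga)+n.
\end{equation}
Bott's function $\Bott\colon S^1\to\Z$ of $\ga$ is invariant under conjugation, has average $\Delta(\ga)$, and is locally constant away from the eigenvalues of the linearized Poincar\'e map. It satisfies $\czl(\ga^j)=\sum_{z^j=1}\Bott(z)$. Let $S^+_\ga(z)=\lim_{\ep\to0^+}\Bott(e^{i\ep}z)-\Bott(z)$ be the splitting number, and put
\[
\bmu(\ga)=\czl(\ga)+S^+_\ga(1).
\]
If the eigenvalue $1$ has algebraic multiplicity $2e$, then \cite[Section 9.1]{Lon}
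\begin{equation}\label{split}
\czl(\ga)\le\bmu(\ga)\le\czu(\ga)\le\bmu(\ga)+e\le\bmu(\ga)+n .
\end{equation}
Bott's formula for splitting numbers gives
\begin{equation}\label{bott}
\bmu(\ga^j)=\sum_{z^j=1}\bigl(\Bott(z)+S^+_\ga(z)\bigr).
\end{equation}
In particular, $\bmu(\ga^j)-\czl(\ga^j)$ and $\czu(\ga^j)-\bmu(\ga^j)$ depend only on which eigenvalues of $\ga$ are $j$-th roots of unity.

Set $\langle x\rangle=1-2(x-\lfloor x\rfloor)$ for $x\notin\Z$ and $\langle x\rangle=0$ for $x\in\Z$. This function is odd, $1$-periodic and continuous off $\Z$. Let $\theta_1,\theta_2,\dots\in\R/\Z$ be the finitely many points where the right limit of $t\mapsto\Bott(e^{2\pi it})$ is smaller than the left limit, each repeated according to the size of the jump. The mean of the two one-sided limits at $t$ equals $\Delta(\ga)+\frac12\sum_a(\langle\theta_a+t\rangle+\langle\theta_a-t\rangle)$. By symmetry, the right side of \eqref{bott} is the sum of these means over $t\in\frac1j\Z/\Z$. Hence
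\begin{equation}\label{iter}
\bmu(\ga^j)=j\Delta(\ga)+\sum_a\langle j\theta_a\rangle .
\end{equation}

\subsection{Symplectic homology}

We refer to \cite{BO,GG,CGG1} for this material. Let $\Sigma$ be the set of periods of closed orbits; it is discrete. For a field $\F$, the spaces $SH^{<t}_*(W;\F)$ form a graded persistence module. For small $\ep>0$, the homology in the window $(t-\ep,t+\ep)$ is the direct sum of the local homologies $SH_*(\ga;\F)$ of the orbits of period $t$.

The equivariant local homology $HC_*(\ga)$, taken over $\Q$, is supported in $[\czl(\ga),\czu(\ga)]$, and
\begin{equation}\label{gysin}
SH_*(\ga;\Q)\cong HC_*(\ga)\oplus HC_{*-1}(\ga).
\end{equation}
We call $\ga$ \emph{visible} if $HC_*(\ga)\ne0$. Non-degenerate simple orbits are visible. The groups $HC_*(\ga)$ are the building blocks of $HC_*(\xi)$ and satisfy the usual Morse inequalities. By (V) and \cite{BO},
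\begin{equation}\label{total}
HC_j(\xi)\cong\bigoplus_{i\ge0}H^{n+2+2i-j}(W;\Q).
\end{equation}
In particular $HC_{n+2}(\xi)\ne0$.

By (V), a non-zero multiple of the unit vanishes in $SH^{<C}(W;\Z)$ for some $C>0$. The structure maps of the persistence module are given by multiplication with the unit; see \cite{GS}. After increasing $C$, it follows that
\begin{equation}\label{bars}
\text{for all large primes $p$, every bar over $\F_p$ has length at most $C$.}
\end{equation}

\subsection{Local homology under iteration}

The next lemma is a form of the classical results of Gromoll and Meyer \cite{GM}. We include a proof because the coefficients matter.

\begin{lemma}\label{local}
Let $\ga$ be a simple orbit, and put $h_s(\ga^j)=\dim HC_{\bmu(\ga^j)+s}(\ga^j)$.
\begin{itemize}
\item[(a)] The dimension of $SH_*(\ga^j;\Q)$ is bounded in $j$. For all large primes $p$, the graded dimensions of $SH_*(\ga^j;\F_p)$ and $SH_*(\ga^j;\Q)$ agree for every $j$.
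\item[(b)] If $a$ is odd and $\nu(\ga^{aj})=\nu(\ga^j)$, then $h_*(\ga^{aj})=h_*(\ga^j)$. If $\ga$ is non-resonant, then $h_*(\ga^a)=h_*(\ga)$ for every $a$.
\item[(c)] If $HC_*(\ga^j)$ is non-zero in degree $\czu(\ga^j)$, it vanishes in all other degrees.
\item[(d)] If $HC_*(\ga^j)$ is non-zero in degree $\czl(\ga^j)$ for some $j$, then $HC_*(\ga)$ is non-zero in degree $\czl(\ga)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be a strictly convex radial Hamiltonian on the symplectization for which $\ga$ corresponds to a circle $\Gamma$ of $1$-periodic points. Then $SH_*(\ga^j)$ is the local Floer homology of $jH$ at $\Gamma$. A neighborhood of $\Gamma$ embeds symplectically in $\R^{2n+2}$, so we may regard $H$ as a compactly supported function there.

Take $N$ even and so large that $\vr_H^{1/N}$ has a generating function. Let $S_j$ be the discrete action functional of $\vr_H^j$ on $(\R^{2n+2})^{jN}$. It is invariant under cyclic shifts. It has $\Gamma$ as an isolated critical circle, of nullity $\nu(\ga^j)+1$ and of some Morse index $\iota_j$. Since $N$ is even, $\iota_j\equiv\czl(\ga^j)$ mod $2$.

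Filtered Floer homology agrees with the homology of the sublevel sets of a generating function \cite{MO,Vit}. We apply this after a perturbation away from $\Gamma$ that leaves no other critical points on its level $c$. Together with the Gromoll--Meyer splitting lemma, this gives
\begin{equation}\label{GM}
SH_{\czl(\ga^j)+i}(\ga^j;\F)\cong H_i\bigl(\{f_j<c\}\cup\Gamma,\{f_j<c\};\F\otimes\mathfrak o_j\bigr).
\end{equation}
Here $f_j$ is the restriction of $S_j$ to a characteristic manifold $Y_j\supset\Gamma$ of dimension $\nu(\ga^j)+1$, and $\mathfrak o_j$ is the orientation local system of the negative bundle over $\Gamma$.

We choose the splittings equivariantly. Then $a$-fold repetition embeds $Y_j$ into $Y_{aj}$, and $f_{aj}=af_j$ on $Y_j$. If $\nu(\ga^{aj})=\nu(\ga^j)$, then $Y_{aj}=Y_j$. In that case $\mathfrak o_{aj}$ differs from $\mathfrak o_j$ by the orientation system of a bundle $E$, on whose fibers $\Z_a$ acts without non-zero fixed vectors.

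Since $\nu(\ga^j)=\nu(\ga^{\gcd(j,m)})$, only finitely many pairs and local systems occur in \eqref{GM}. Their integral homology is finitely generated, and (a) follows.

For (b), it suffices by \eqref{bott} and \eqref{gysin} to show that $E$ is orientable. If $a$ is odd, then $E$ has a complex structure. Now let $j=1$ and let $\ga$ be non-resonant, so that $E$ has even rank $\iota_a-\iota_1$. The one-step shift $\varsigma$ acts on $E$ and covers the rotation of $\Gamma$ by $1/N$. If $E$ were not orientable, then $\varsigma^N$ would reverse the orientation of the fibers, because $N$ is even. But $\varsigma^N$ is orthogonal and does not have the eigenvalue $1$, so its determinant is $(-1)^{\operatorname{rank}E}=1$. This proves (b). The same argument shows that $\mathfrak o_1$ is trivial, since $\varsigma^N$ is the identity on $(\R^{2n+2})^N$.

In (c), the right side of \eqref{GM} is non-zero for $i=\dim Y_j$. Hence $\Gamma$ is a local maximum of $f_j$, and the homology is that of $(Y_j,Y_j\setminus\Gamma)$. It lives in the top two degrees, and \eqref{gysin} gives the claim.

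In (d), the right side of \eqref{GM} is non-zero for $i=0$. Hence $\Gamma$ is a local minimum of $f_j$, and therefore of $f_1$. As $\mathfrak o_1$ is trivial, \eqref{GM} is non-zero for $j=1$ and $i=0$.
\end{proof}

\section{The equality case of the Smith inequality}\label{sec:smith}

\subsection{Equivariant Floer homology}

We recall the results of Shelukhin and Zhao \cite{SZ}, which extend those of Seidel \cite{Sei}, and rewrite them with homological grading.

Let $p$ be an odd prime and let $\vr$ be a compactly supported Hamiltonian diffeomorphism of the completion of $W$. Let $I$ be a bounded interval such that the endpoints of $pI$ are not action values of $\vr^p$. Let $K$ be the Floer complex over $\F_p$ of $\vr^p$ in the window $pI$, defined using a small perturbation of $\vr$. Its homology carries the operator $\sigma$ induced by $\vr$, and $\sigma^p=1$.

The equivariant complex is $K^\eq=K\otimes\F_p[u]\otimes\Lambda[\theta]$, where $\deg u=-2$ and $\deg\theta=-1$. Its differential is $\F_p[u]$-linear and has the following properties.
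\begin{itemize}
\item[(E1)] The span $F^i$ of the elements $x\otimes u^a\theta^b$ with $2a+b\ge i$ is a subcomplex, and $F^i/F^{i+1}$ computes $H(K)$. The first differential of the resulting spectral sequence is $1-\sigma$ for even $i$ and $1+\sigma+\dots+\sigma^{p-1}$ for odd $i$.
\item[(E2)] Cutting the window in two gives a short exact sequence of equivariant complexes, compatible with the filtrations $F^i$.
\item[(E3)] The rank of $H(K^\eq)$ over $\F_p[u]$ is $2\dim HF^I(\vr)$.
\end{itemize}
Property (E3) is the main theorem of \cite{SZ}. It implies the Smith inequality, which for symplectic homology reads \cite{CGG1}
\begin{equation}\label{smith}
f(pt)\ge f(t),\qquad\text{where } f(t)=\dim SH^{<t}(W;\F_p)\text{ and }pt\notin\Sigma .
\end{equation}
If $\vr$ is generated by an autonomous Hamiltonian, then $\sigma=1$ in every window \cite{PS}. This remains true after perturbations that are small relative to the window.

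\subsection{Levels of maximal dimension}

Let $p$ be an odd prime large enough for \eqref{bars} and Lemma \ref{local}(a). Every bar through $t$ ends in $(t,t+C]$, so $f$ is bounded; cf.\ \cite{CGG2}. Let $f_{\max}$ be its maximum on $(0,\infty)\setminus\Sigma$. Let $J$ be an open interval disjoint from $\Sigma$ on which $f=f_{\max}$.

\begin{proposition}\label{key}
Let $t\in\Sigma\cap p^NJ$, where $N\ge1$, and suppose that $t/p\notin\Sigma$. For every $j$, the following three numbers are equal:
\begin{itemize}
\item the sum of $\dim HC_j(\ga)$ over the orbits $\ga$ of period $t$;
\item the number of bars of degree $j+1$ over $\F_p$ that start at $t$;
\item the number of bars of degree $j-1$ over $\F_p$ that end at $t$.
\end{itemize}
\end{proposition}

\begin{proof}
None of the numbers $t/p^i$, $i\ge1$, lies in $\Sigma$. Thus $f(t/p)=f_{\max}$ by \eqref{smith}.

\smallskip\noindent{\bf Step 1. The Hamiltonian.}
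Choose $a>t$ with $pa\notin\Sigma$. Let $H=h(r)$ vanish on $W$, be strictly convex for $1<r<2$, have slope $a$ for $2\le r\le R$, and then be concave and constant for $r\ge R+1$. Put $\vr=\vr_H^1$. For large $R$, the fixed points of $\vr$ and $\vr^p$ in $\{r\ge R\}$ have action less than $-p$, so they play no role.

The Reeb orbits of period $t$ give a finite union $\Gamma$ of circles of fixed points of $\vr^p$, all of the same action $\tau$. For small $\eta>0$ we have
\[
HF^{(-p,\tau\pm\eta)}(\vr^p)\cong SH^{<t\pm0}(W),\qquad HF^{(-1,(\tau\pm\eta)/p)}(\vr)\cong SH^{<t/p}(W).
\]
Since $t/p\notin\Sigma$, the map $\vr$ acts on each circle of $\Gamma$ as a rotation of order exactly $p$.

\smallskip\noindent{\bf Step 2. A perturbation.}
Around one point of each circle take a small Darboux box with coordinates $(\vartheta,H,w)$ in which $X_H=\partial_\vartheta$. We may assume that these boxes and their first $p-1$ images under $\vr$ are pairwise disjoint.

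Let $g(\vartheta)\ge0$ be a bump function that is positive exactly on a small interval $(-\delta,\delta)$, where its only critical point is $0$. Let $\psi$ be the time-one map of $\ep g(\vartheta)\chi(H,w)$ in each box, where $\chi$ is a cut-off function equal to $1$ near $\Gamma$. Put $\tilde\vr=\psi\circ\vr$.

For small $\ep$, a $p$-periodic orbit of $\tilde\vr$ with action in $[\tau-\eta,\tau+\eta]$ is close to $\Gamma$. It therefore meets the support of $\psi$ at most once per period, at a point near which $\chi=1$. There $\psi$ changes $H$ by $\pm\ep g'(\vartheta)$, whereas $\vr$ preserves $H$. Hence $g'(\vartheta)=0$, the point is fixed by $\psi$, and the orbit lies in $\Gamma$.

Thus each circle is replaced by $p$ closed arcs of action $\tau$ and $p$ points of action $\tau-\ep g(0)$. The map $\tilde\vr$ permutes the arcs cyclically, and likewise the points. In a narrow window around an isolated action value, Floer homology is the direct sum of the local homologies of the components of the fixed point set, and $\sigma$ permutes the summands accordingly. So the homology at each of these two action values is a free $\F_p[\Z_p]$-module.

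Let $A$, $A'$ and $Q=A'/A$ be the complexes of $\tilde\vr^p$ in the windows $(-p,\tau-\eta)$, $(-p,\tau+\eta)$ and $(\tau-\eta,\tau+\eta)$. Their homologies are the same as for $\vr^p$, and $\sigma=1$ on them. We have just shown that there is an exact sequence $0\to Q_0\to Q\to Q_1\to0$ of action windows with $H(Q_0)$ and $H(Q_1)$ free over $\F_p[\Z_p]$.

\smallskip\noindent{\bf Step 3. The class $u$ acts as zero on $H(Q^\eq)$.}
By freeness and (E1), the second page of the spectral sequence of $F^iQ_e^\eq$, $e=0,1$, is concentrated in filtration $i$. Hence the map $H(F^{i+1}Q_e^\eq)\to H(F^iQ_e^\eq)$ is zero for all $i\ge0$.

Take a class in $H(F^2Q^\eq)$. Its image in $H(F^1Q_1^\eq)$ vanishes, so by (E2) its image in $H(F^1Q^\eq)$ comes from $H(F^1Q_0^\eq)$. It therefore vanishes in $H(F^0Q^\eq)$. Since $F^2=uF^0$, this proves the claim.

\smallskip\noindent{\bf Step 4. Counting.}
Write $P_K(z)$ for the Poincar\'e series of $H(K)$. As $\sigma=1$, property (E1) gives
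\begin{equation}\label{modu}
P_{K^\eq/u}=(1+z^{-1})P_K\qquad\text{for }K=A,\ A',\ Q .
\end{equation}
For $K=A$ or $A'$, the total dimension of $H(K^\eq/u)$ is thus at most $2f_{\max}$. This dimension also equals the rank of $H(K^\eq)$ plus twice the number of its cyclic torsion summands. By (E3), the rank is $2f(t/p)=2f_{\max}$. Hence $H(A^\eq)$ and $H(A'^\eq)$ are free, and by \eqref{modu} their Poincar\'e series are $P_A/(1-z^{-1})$ and $P_{A'}/(1-z^{-1})$.

Step 3 and \eqref{modu} give $P_{Q^\eq}=P_Q$. The connecting map from the torsion module $H(Q^\eq)$ to the free module $H(A^\eq)$ vanishes. Therefore
\begin{equation}\label{jump}
P_{A'}-P_A=(1-z^{-1})P_Q .
\end{equation}
Let the Laurent polynomials $\mathsf b(z)$ and $\mathsf e(z)$ count, by degree, the bars that start and end at $t$. Then $P_{A'}-P_A=\mathsf b-\mathsf e$ and $P_Q=\mathsf b+z\mathsf e$. Substituting in \eqref{jump} gives $\mathsf b=z^2\mathsf e$, so $P_Q=(1+z)z\mathsf e$. By Lemma \ref{local}(a) and \eqref{gysin}, $z\mathsf e$ is then the Poincar\'e polynomial of the sum of the groups $HC_*(\ga)$ over the orbits of period $t$.
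\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $\ga_1,\dots,\ga_q$ be the simple orbits. Denote their periods by $T_i$, their mean indices by $\Delta_i$, and the numbers appearing in \eqref{iter} by $\theta_{i,a}$.

\subsection{Common index jumps}

The following is a variant of the common index jump theorem \cite{LZ} and of index recurrence \cite{GG,CGG1}. Pairs of opposite jumps were used in \cite{DLW,GGM}. No hypothesis on the indices is made in this subsection.

Fix $L>0$ and an integer $l_0$ with $l_0T_i>L+C+1$ for all $i$. An \emph{$\ep$-recurrence} consists of a number $T$ and integers $k_i$, $d_i$ such that $m\,l_0!$ divides each $k_i$ and
\[
|k_iT_i-T|<\ep,\qquad |k_i\Delta_i-d_i|<\ep,\qquad \operatorname{dist}(k_i\theta_{i,a},\Z)<\ep .
\]
Recurrences can be added and subtracted, and the errors add up. The return times of a linear flow on a torus to a neighborhood of the origin are relatively dense. Hence, for any $\ep$ and $p$, the numbers $T$ coming from $\ep$-recurrences with all $k_i$ divisible by $p$ are relatively dense in $\R$.

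Given a recurrence with all $k_i>l_0$, choose homogeneous bases of the spaces $HC_*(\ga_i^{k_i+l})$, $|l|\le l_0$, and call their elements \emph{generators}. A generator is \emph{negative}, \emph{central} or \emph{positive} according to the sign of $l$. Its \emph{action} is $(k_i+l)T_i$, its \emph{position} is $lT_i$, and its \emph{reduced degree} is its degree minus $d_i$.

\begin{proposition}\label{rec}
For every $L$ there are two recurrences $\mathcal R^+$ and $\mathcal R^-$, each with the following properties.
\begin{itemize}
\item[(G1)] For $0<l\le l_0$, a basis element of $HC_j(\ga_i^l)$ corresponds to a positive generator of reduced degree $j$ and position $lT_i$, and to a negative generator of reduced degree $j-2\bmu(\ga_i^l)$ and position $-lT_i$. This accounts for all non-central generators.
\item[(G2)] Central generators have reduced degree at most $n$. If $\ga_i$ has one of reduced degree $n$, then it has none of any other degree.
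\item[(G3)] A generator of smaller position has smaller action. Generators of equal non-zero position have equal action.
\item[(G4)] Each generator with position in $[-L,L]$ has a \emph{successor}, whose reduced degree is larger by $2$ and whose action is larger by an amount in $(0,C]$. Symmetrically, it has a \emph{predecessor}. These two assignments are inverse to each other.
\end{itemize}
The two recurrences are related as follows.
\begin{itemize}
\item[(G5)] The numbers $\bmu(\ga_i^{k_i^\pm})-d_i^\pm$ are opposite. There is no pair $i,i'$ with $k_i^\pm T_i<k_{i'}^\pm T_{i'}$ for both signs.
\end{itemize}
\end{proposition}

\begin{proof}
Properties (G1)--(G3) hold for every $2\ep$-recurrence with all $k_i>l_0$, once $\ep$ is small. Indeed, $k_i\theta_{i,a}\in\Z$ whenever $\theta_{i,a}$ is rational. So \eqref{iter} gives
\begin{equation}\label{reflect}
\bmu(\ga_i^{k_i\pm l})=d_i\pm\bmu(\ga_i^l),\qquad 0<l\le l_0,
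\end{equation}
because both sides are integers and their difference tends to $0$ with $\ep$. Moreover, $k_i\pm l=al$ with $a\equiv\pm1$ mod $m$. Thus Lemma \ref{local}(b) yields (G1). Property (G2) follows from \eqref{mean} and Lemma \ref{local}(c). For (G3), note that if $T_i/T_{i'}$ is rational, then $k_iT_i=k_{i'}T_{i'}$ for small $\ep$.

Fix an $\ep$-recurrence $\mathcal R^0$ with all $k_i^0>l_0$. Next fix a prime $p>l_0+\max_ik_i^0$ as in Section \ref{sec:smith}, and let $\ep'<\ep$. The intervals $p^NJ$ become arbitrarily long. So there is an $\ep'$-recurrence $\mathcal R'$, with $T'$ arbitrarily large and all $k_i'$ divisible by $p$, such that some $p^NJ$ contains all points within distance $T^0+L+C+1$ of $T'$. Put $\mathcal R^\pm=\mathcal R'\pm\mathcal R^0$.

For $|l|\le l_0$, the multiplicities $k_i^\pm+l$ are prime to $p$. Hence Proposition \ref{key} applies at every period $t$ with $|t-T^\pm|\le L+C+2\ep$. At each such $t$, match the generators of degree $j$ with the bars of degree $j+1$ starting at $t$, and also with the bars of degree $j-1$ ending at $t$. By \eqref{bars}, following these bars gives successors and predecessors, whose degrees differ by $2$ from that of the given generator.

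It remains to see that the reduced degrees also differ by $2$. If $\Delta_i/T_i=\Delta_{i'}/T_{i'}$, then $d_i^\pm=d_{i'}^\pm$ for small $\ep$. Otherwise $|d_i^\pm-d_{i'}^\pm|$ tends to infinity with $T'$, while reduced degrees stay bounded. So for large $T'$ no bar joins generators with different $d_i$. This proves (G4).

Finally, let $\ep'$ be small relative to $\mathcal R^0$. Then \eqref{iter} gives $\bmu(\ga_i^{k_i^\pm})-d_i^\pm=\pm(\bmu(\ga_i^{k_i^0})-d_i^0)$. If $T_i/T_{i'}$ is irrational, then $k_i^0T_i-k_{i'}^0T_{i'}\ne0$, so the numbers $k_i^\pm T_i-k_{i'}^\pm T_{i'}$ have opposite signs. If it is rational, both numbers vanish. This proves (G5).
\end{proof}

\subsection{Crossing the jump}

Assume now that all visible orbits satisfy $\czl\ge k\ge1$. By (G1) and \eqref{split},
\begin{equation}\label{sides}
\text{the reduced degree is $\ge k$ for positive generators and $\le n-k$ for negative ones.}
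\end{equation}
The action is strictly monotone along a chain of successors or of predecessors. Hence the central generators in such a chain belong to distinct simple orbits.

\begin{lemma}\label{cross}
Fix a parity. Let $\ga$ have the least period among the orbits whose local homology is non-zero in some degree of that parity, and let $D$ be such a degree. Put $D^-=D-2\bmu(\ga)$, and let $L$ be at least the period of $\ga$.
\begin{itemize}
\item[(a)] For every $j\equiv D$ mod $2$ with $D^-<j<k$ there is a central generator of reduced degree $j$, and these can be chosen on distinct simple orbits. Their number is at least $(k-D^--2)/2\ge(3k-D-2)/2$.
\item[(b)] We have $D\le n+2$. If $D=n+2$, there is a central generator of reduced degree $n$.
\item[(c)] We have $2q\ge D+k-n-2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x^+$ and $x^-$ be the generators of reduced degrees $D$ and $D^-$ given by (G1). By (G1), (G3) and the choice of $\ga$, every generator of the given parity with action strictly between those of $x^-$ and $x^+$ is central.

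So the iterated successors of $x^-$ are central until a positive one appears. By \eqref{sides}, that one has reduced degree at least $k$. Since $\bmu(\ga)\ge k$, this proves (a).

Likewise, the iterated predecessors of $x^+$ are central until a negative one appears. The first predecessor has reduced degree $D-2$, so (b) follows from (G2) and \eqref{sides}. At most $q$ of the predecessors are central. Hence $D-2q-2\le n-k$, which is (c).
\end{proof}

\subsection{Proof of Assertion A}

By \eqref{total}, some orbit has local homology in degree $n+2$. Hence $k\le n+2$, and Lemma \ref{cross} applies to the parity of $n$. Thus either $D\le n$ or $D=n+2$.

If $k=n+2$, then $D^-\le-n-2$, and part (a) gives the $n+1$ degrees $-n,-n+2,\dots,n$. If $k=n+1$, then $D^-\le-n$, and it gives the $n$ degrees $-n+2,\dots,n$. In both cases $q\ge k-1$.

Let $k\le n$. If $D\le n$, part (a) gives $q\ge(3k-n-2)/2$. If $D=n+2$, it gives at least $(3k-n-4)/2$ simple orbits with a central generator of reduced degree less than $n$. Part (b) gives one more orbit, which is different from these by (G2). In either case
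\[
q\ge\left\lceil\frac{3k-n-2}{2}\right\rceil=k-1-\left\lfloor\frac{n-k}{2}\right\rfloor .
\]
Finally, adding the inequality $2q\ge3k-D-2$ from part (a) to that of part (c) gives $4q\ge4k-n-4$. Hence $q\ge k-1-\lfloor n/4\rfloor$. \qed

\subsection{Proof of Assertion B}

We first record a consequence of Lemma \ref{cross}(a).
\begin{itemize}
\item[$(*)$] If a visible orbit $\ga$ of least period has local homology in a degree $D\le\bmu(\ga)$, then $q\ge k-1$.
\end{itemize}
Indeed, in that case $D^-\le-k$. This settles case (i), since a closed orbit of least period is simple.

In case (ii), let $\ga_1$ be non-degenerate and non-resonant. By Lemma \ref{local}(b) and (G5), it has central generators in $\mathcal R^\pm$ of reduced degrees $\pm\mu_0$, for some integer $\mu_0$. Let $N^\pm$ be the numbers of their central iterated successors. These belong to simple orbits $\ga_i$ with $k_i^\pm T_i>k_1^\pm T_1$, so $N^++N^-\le q-1$ by (G5). The next successors are positive, so
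\[
\pm\mu_0+2N^\pm+2\ge k .
\]
Adding the two inequalities gives $q\ge k-1$.

In case (iii), let $s$ be the largest integer such that $h_s(\ga)\ne0$ for some closed orbit $\ga$. If $s\le0$, then $(*)$ applies. If $s>0$, then $\ga$ is degenerate, so it is an iterate of a non-resonant simple orbit, say $\ga_1$. By Lemma \ref{local}(b) and (G5), $\ga_1$ has central generators in $\mathcal R^\pm$ of reduced degrees $s\pm\mu_0$.

Let $N^\pm$ now be the numbers of their central iterated predecessors. Again $N^++N^-\le q-1$. By (G1) and the choice of $s$, every negative generator has reduced degree at most $s-k$. Therefore
\[
s\pm\mu_0-2N^\pm-2\le s-k ,
\]
and adding gives $q\ge k-1$. \qed

\subsection{Proof of Assertion C}

Suppose that $q=1$. Some iterate $\ga_1^j$ has local homology in degree $k_-$. Since $\czl(\ga_1^j)\ge k_-$, this degree equals $\czl(\ga_1^j)$. By Lemma \ref{local}(d), $\ga_1$ has local homology in degree $\czl(\ga_1)\le\bmu(\ga_1)$. Then $(*)$ gives $q\ge k_--1\ge2$, a contradiction. \qed

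\section{Proofs of Theorems \ref{sharp} and \ref{gap}}\label{sec:rest}

\subsection{Proof of Theorem \ref{sharp}}

Take $k=n+1$ or $k=n$, according to the hypothesis. All mean indices are positive. Indeed, if $\Delta_i\le0$, then $d_i\le0$, and \eqref{reflect} gives $\bmu(\ga_i^{k_i-1})<0$, which is impossible. So the numbers $c_j=\sum_\ga\dim HC_j(\ga)$, summed over all closed orbits, are finite.

By \eqref{total}, $b_j=\dim HC_j(\xi)$ equals $1$ for $j=n+2,n+4,\dots$ and $0$ otherwise. The Morse inequalities say that $c_j=b_j+r_j+r_{j+1}$ for some integers $r_j\ge0$, with $r_j=0$ for $j\le n$.

\smallskip\noindent{\bf Case 1.} $c_j=0$ for all $j\not\equiv n$ mod $2$.

Then $c_j=b_j$ for all $j$. So the visible orbits form a sequence $\beta_1,\beta_2,\dots$, where $\beta_i$ has one-dimensional local homology in degree $n+2i$. By (G1), (G3) and (G4) with $L$ large, their periods increase strictly.

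The non-degenerate simple orbit is some $\beta_i$, and $\bmu(\beta_i)=n+2i$. Its negative generator has reduced degree $-n-2i$. At most $i-1$ of its iterated successors are negative, and the first positive one has reduced degree at least $n+2$. At least $n+i$ successors come before that one, so at least $n+1$ are central. Hence $q\ge n+1$.

\smallskip\noindent{\bf Case 2.} $c_j\ne0$ for some $j\not\equiv n$ mod $2$.

Apply Lemma \ref{cross} to the parity of $n+1$. By part (b), $D\le n+1$. Part (a) then gives $k-1$ simple orbits with a central generator of reduced degree less than $n$.

Let $z$ be the number of central generators of reduced degree $n$. For any $j\ge n$ and large $L$, (G4) gives a bijection between the generators of reduced degrees $j$ and $j+2$. By (G1), (G2) and \eqref{sides}, this means that
\[
z+c_n=c_{n+2},\qquad c_j=c_{j+2}\quad\text{for }j\ge n+1 .
\]
In particular the $c_j$ are bounded, and so are the $r_j$. Comparing the alternating sums of $c_j$ and $b_j$ gives $c_{n+2}=c_{n+1}+1$. Also $c_n=r_{n+1}\le c_{n+1}$. Hence $z\ge1$, in both $\mathcal R^+$ and $\mathcal R^-$.

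By (G2), an orbit with a central generator of reduced degree $n$ is different from the $k-1$ orbits already found. This finishes the proof for $k=n+1$.

For $k=n$ it suffices to show that no $\ga_i$ has such a generator in both $\mathcal R^+$ and $\mathcal R^-$. Note that if $\ga_i$ has one in $\mathcal R^-$, then $\ga_i^{k_i^-}$ has local homology in its top degree $\czu$. By the proof of Lemma \ref{local}, the same function appears in \eqref{GM} for $j=k_i^-$ and $j=k_i^+$, up to a positive factor. So $\ga_i^{k_i^+}$ has local homology at most in its top degree. Hence $\ga_i$ is not among the $k-1$ orbits found in $\mathcal R^+$, provided that these do not have their generators in the top degree.

To avoid this last proviso, we count the $k-1$ orbits more carefully. Suppose that $q\le n$. Then $q=n$, the chain of Lemma \ref{cross}(a) in $\mathcal R^+$ has exactly $n-1$ central generators, of reduced degrees $3-n,\dots,n-1$, and the same holds in $\mathcal R^-$. Moreover, in each of $\mathcal R^\pm$ exactly one simple orbit has a central generator of reduced degree $n$, and every other simple orbit has a central generator in that chain. For the orbit $\ga_i$ with reduced degree $n$ in $\mathcal R^-$, we have $\czu(\ga_i^{k_i^-})=d_i^-+n$. By (G5) and \eqref{bott}, the numbers $\czu(\ga_i^{k_i^\pm})-d_i^\pm$ differ by an even integer. So a generator of $\ga_i$ in the top degree in $\mathcal R^+$ has the parity of $n$, whereas the chain has the parity of $n+1$. Thus $\ga_i$ is not in the chain, and it must be the orbit with reduced degree $n$ in $\mathcal R^+$.

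Hence $\czu(\ga_i^{k_i^\pm})=d_i^\pm+n$ for both signs. The difference $\czu-\bmu$ is the same for these two iterates, so (G5) shows that it equals $n$. By \eqref{split}, they are totally degenerate, contrary to the hypothesis. \qed

\subsection{Proof of Theorem \ref{gap}}

By Remark \ref{visible}, it suffices to show that every visible orbit satisfies $\czl\ge k$. By hypothesis, no orbit has local homology in degree $k-1$.

Suppose that $HC_j(\ga)\ne0$ for some $j<k-1$ with $j\equiv k-1$ mod $2$. Take $L$ larger than the period of $\ga$ plus $(k-j)C+1$. By (G3) and (G4), the iterated successors of the corresponding positive generator are positive and reach the reduced degree $k-1$. By (G1), this contradicts the hypothesis.

So all local homology vanishes in the degrees $k-1,k-3,\dots$. For $j=k-2,k-4,\dots$ it follows that $\bigoplus_\ga HC_j(\ga)\cong HC_j(\xi)$, which is zero because $j<k_-$. Hence a visible orbit has local homology only in degrees at least $k$. It then satisfies $\czu\ge k$, and the hypothesis gives $\czl\ge k$. \qed

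\end{document}
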